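\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{conjalpha}[thmalpha]{Conjecture}
\newtheorem{coralpha}[thmalpha]{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{facts}[thm]{Facts}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\cA}{\mathcal A}
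\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbV}{\mathbb V}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\bbQ}}
\newcommand{\Zbar}{\overline{\bbZ}}

\begin{document}
\title{The Frobenius divisibility conjecture\\ for subfactors and fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the dimension of every vertex on the principal graphs of a finite depth subfactor divides the global even dimension.
The same holds for the simple objects of any spherical fusion category, which proves Kaplansky's sixth conjecture on semisimple Hopf algebras.
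The proof constructs a $p$-adic norm on morphism spaces for which the degeneracy of the trace pairing is bounded by the global dimension.
It also shows that the $6j$-symbols of a spherical fusion category can be chosen integral away from the global dimension.
For a $3^G$ subfactor planar algebra, this confines the denominators of the structure constants to the primes dividing $|G|(|G|^2+4)$.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Since Haagerup's work at small index \cite{Haa94}, two basic problems in subfactor theory have been to decide which graphs are principal graphs, and to understand the numbers from which their planar algebras are built.
Izumi's $3^G$ subfactors \cite{Izu01,Izu18} are a standard test case.
Let $n=|G|$, and let $d$ be the positive root of $d^2=nd+1$.
The even half has $n$ invertible objects and $n$ objects of dimension $d$, so its global dimension is
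$$
D=n(1+d^2).
$$
For odd $n$, Liu and Penneys \cite{LP15} showed that the reduced planar algebra is generated by 2-box projections $p_g$ satisfying a Yang--Baxter relation, and left its structure constants undetermined.
Fusion categories with these fusion rules were recently constructed for all odd cyclic groups by Huang \cite{Hua26} and by Gannon, Schopieray and Yadav \cite{GSY26}, and related near-group categories were constructed by Radchenko and Wheeler \cite{RW26}.
The last two articles prove integrality of the structure constants at the primes above $2$, by arguments special to their equations.

Some integrality is already visible on the graphs.
The branch point of the $3^G$ graph has dimension $(d-1)\sqrt{d+1}$, and each dual Haagerup tail has even vertices of dimensions $d\pm1$.
Since $(d-1)(d+1)=nd$ and $d$ is a unit, all of these divide $D$.
Here and below, $a$ \underline{divides} $b$ if $b/a$ lies in the ring $\Zbar$ of algebraic integers.
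This is the analog of Frobenius' theorem that the degree of an irreducible character divides the order of the group, and it has long been expected to hold in general.

\begin{conjalpha}\label{conj:Main}
\mbox{}
\begin{enumerate}[(1)]
\item
The dimension of a simple module over a finite dimensional semisimple complex Hopf algebra $H$ divides $\dim H$.
\item
The dimension of a vertex on either principal graph of a finite depth subfactor planar algebra divides the sum of the squared dimensions of the even vertices.
\end{enumerate}
\end{conjalpha}

Part (1) is Kaplansky's sixth conjecture \cite{Kap75}.
Part (2) is the unitary case of the question of Etingof, Nikshych and Ostrik whether every fusion category has the \underline{strong Frobenius property} \cite{ENO11}.
They proved this property for weakly group-theoretical categories.
Earlier, Nichols and Richmond proved (1) for modules of dimension two \cite{NR96}, and Etingof and Gelaki proved divisibility for modular categories and quasitriangular Hopf algebras \cite{EG98}.
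Larson proved (1) when $H$ has a Hopf order over a number ring \cite{Lar72}, but Cuadra and Meir found that such an order need not exist \cite{CM16}.
To our knowledge both parts have remained open.

For a simple object $X$ of a multifusion category, let $|X|^2$ be M\"uger's squared norm, which equals $\dim(X)^2$ in the spherical case \cite{ENO05}.
Our main theorem is the following.

\begin{thmalpha}\label{thm:Main}
Let $\cM$ be an indecomposable multifusion category over $\bbC$ whose diagonal components have global dimension $D$.
Then $|X|^2$ divides $D^2$ for every simple $X\in\cM$.
In particular, every pseudo-unitary fusion category has the strong Frobenius property, and Conjecture \ref{conj:Main} is true.
\end{thmalpha}

In place of a Hopf order, we put a $p$-adic norm on the morphism spaces of a spherical fusion category $\cC$.
Composition and tensor product are contractive for this norm, and
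\begin{equation}\label{eq:Main}
|\dim\cC|\cdot\|f\|\ \leq\ \sup_{\|g\|\leq1}|\tr(gf)|\ \leq\ \|f\|.
\end{equation}
Divisibility follows by taking $f$ to be a central idempotent.
The construction has three steps.

First, in Section \ref{sec:Links}, we show that the link invariants of the Drinfeld center of $\cC$ are algebraic integers.
The tool is the theory of harmonic maps into buildings.
Its archimedean counterpart, nonabelian Hodge theory, was applied to modular categories by Godfard \cite{God24}.
Integrality of this kind is expected, and is known for quantum groups.
We prove it because we need it, and claim no priority for the statement.

Second, in Section \ref{sec:Coupons}, we extend integrality from links in $S^3$ to graphs in all closed 3-manifolds, after choosing suitable bases for the vertices.
The model is the integral TQFT of Murakami, Masbaum--Roberts and Gilmer \cite{Mur95,MR97,Gil04}.
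The bases come from invariant theory, which was brought to bear on such questions by Meir \cite{Mei17} and Etingof \cite{Eti18}.

Third, in Section \ref{sec:Norm}, we pass from the center to $\cC$ by a spectral radius formula, and prove that the constant in \eqref{eq:Main} survives.
This is a normed version of the theorem of Etingof and Ostrik that surjective tensor functors preserve projective objects \cite[Theorem 2.5]{EO04}, and as in their proof, we use Frobenius--Perron growth.

At a prime not dividing $\dim\cC$, the inequalities in \eqref{eq:Main} are equalities.
This gives a converse to the lifting theorem for fusion categories in positive characteristic \cite{ENO05,Eti18}.

\begin{thmalpha}\label{thm:Integral}
A spherical fusion category $\cC$ over $\bbC$ has bases of its trivalent vertex spaces in which all entries of the associators and their inverses lie in $\Zbar[1/\dim\cC]$.
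\end{thmalpha}

\begin{coralpha}\label{cor:3G}
In the reduced planar algebra of any $3^G$ subfactor, every closed diagram labelled by the $p_g$ has its value in $\Zbar\big[\tfrac{1}{n(n^2+4)}\big]$, where $n=|G|$.
\end{coralpha}

Theorem \ref{thm:Main} concerns categorical dimensions.
We do not prove the corresponding statement for Frobenius--Perron dimensions when the category is not pseudo-unitary.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Link invariants of the center}\label{sec:Links}

\begin{assumption}
Through Section \ref{sec:Norm}, $\cC$ is a spherical fusion category over $\bbC$ with $D=\dim\cC$, and $F:\cB\to\cC$ is the forgetful functor from its center $\cB$.
We fix a prime $p$ and an absolute value $|\cdot|$ on $\Qbar$ extending the $p$-adic one.
\end{assumption}

An algebraic number lies in $\Zbar$ exactly when it has absolute value at most $1$ for every such choice.
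We write $\tr$ for the categorical trace and $\Tr$ for the trace of a linear operator.
The letters $x,y,z$ run over representatives of the simple objects of $\cB$, which have dimensions $d_x$ and fusion coefficients $N_{xy}^z$.
We use the following facts from \cite{ENO05,Mug03,BK01}.

\begin{facts}
\mbox{}
\begin{enumerate}[(1)]
\item
$\cC$ and $\cB$ are defined over a number field.
The number $D$ and the dimensions of simple objects are non-zero algebraic integers.
\item
$\cB$ is modular of dimension $D^2$, and both its Gauss sums equal $D$.
Its twists are roots of unity.
\item
$F$ is faithful, preserves traces, and has a right adjoint.
Every simple object of $\cC$ is a summand of some $F(x)$.
\end{enumerate}
\end{facts}

\subsection{Symmetric differentials}

Our one analytic input is the characteristic polynomial of a $p$-adic local system, which we state in terms of power sums.
It is due to Gromov--Schoen \cite{GS92}, Katzarkov \cite{Kat97} and Eyssidieux \cite[\S3.3]{Eys04}.
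See \cite{BBT24,DM24} for recent treatments of its uniqueness and functoriality.

\begin{thm}\label{thm:Harmonic}
Let $k$ be a finite extension of $\bbQ_p$.
To every $k$-local system $\bbV$ of rank $N$ on a smooth complex projective variety $T$ are attached holomorphic symmetric differentials $\sigma_m(\bbV)\in H^0(T,\Sym^m\Omega^1_T)$, for $m\geq1$, with the following properties.
\begin{enumerate}[(1)]
\item
At each point of $T$ there are covectors $\alpha_1,\dots,\alpha_N$ with $\sigma_m(\bbV)=\sum_i\alpha_i^m$ for all $m$.
\item
$\sigma_m$ depends only on the isomorphism class of $\bbV$ and is additive on direct sums.
For every morphism $f:T'\to T$ of smooth projective varieties, $\sigma_m(f^*\bbV)=f^*\sigma_m(\bbV)$.
\item
If $\sigma_m(\bbV)=0$ for all $m$, then the semisimplification of the monodromy is bounded.
In particular, all monodromy eigenvalues have absolute value $1$.
\end{enumerate}
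\end{thm}

\begin{rem}
The $\sigma_m$ come from a pluriharmonic map $u$ from the universal cover of $T$ to the building of norms on $k^N$, equivariant for the semisimplified monodromy.
Off a singular set of codimension two, $u$ maps locally into an apartment $\bbR^N$, and $\alpha_i=\partial u_i$.

Property (2) holds even when $f$ maps into the singular set or $f^*\bbV$ is not semisimple, and we recall the reason.
Measure speeds in the building by the $\bbR^N$-valued distance.
Taking limits, taking midpoints, and passing to associated graded norms can only lower speeds in the majorization order.
For harmonic maps none of these operations lowers the energy, so the speeds, and with them the $\alpha_i$, are unchanged.
\end{rem}

Now let $\bbV$ be a $k$-local system on a smooth quasi-projective variety $U$, and suppose the monodromy around each boundary divisor of each smooth compactification has finite order.
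By Selberg's lemma there is a finite Galois \'etale cover $U'\to U$ on which the monodromy group is torsion free.
The pullback of $\bbV$ then extends over any smooth compactification of $U'$.
By (2) and resolution of singularities, the resulting $\sigma_m$ descends to $U$, is independent of the choices, and again satisfies (1)--(3).

\subsection{Colliding strands}

Let $U_n$ be the space of tuples $(z_0,\dots,z_n)$ of distinct complex numbers.
The action of the pure braid group on $\Hom(1,x_0\otimes\cdots\otimes x_n)$ defines a local system $\bbV(x_0,\dots,x_n)$ on $U_n$, with coefficients in the completion of a number field.
A loop around a boundary divisor is a product of commuting powers of full twists on clusters of strands.
Each full twist is diagonalizable, with eigenvalues that are ratios of products of twists of $\cB$, so it has finite order.
Hence $\sigma_m$ is defined.

\begin{defn}
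Fix $m\geq1$ and $x_0$.
Let $s_{x_1,\dots,x_n}$ be the regular function on $U_n$ obtained by evaluating $\sigma_m(\bbV(x_0,\dots,x_n))$ on the vector field $\partial/\partial z_0$.
\end{defn}

By functoriality, $s_{x_1,\dots,x_n}\,dz_0^m$ is the differential $\sigma_m$ of the restriction to the punctured line $\bbC\setminus\{z_1,\dots,z_n\}$.
Thus $s$ is unchanged when we permute the pairs $(x_j,z_j)$ with $j\geq1$.
Also, $s$ is multiplied by $a^{-m}$ under $z\mapsto az+b$, because this map of $U_n$ is homotopic to the identity.

\begin{lem}\label{lem:Collide}
As a rational function on $(\bbP^1)^{n+1}$, $s_{x_1,\dots,x_n}$ has no pole along $z_j=\infty$ or $z_i=z_j$ for $i,j\geq1$.
Moreover,
$$
s_{x_1,x_2,x_3,\dots,x_n}(z_0,z_2,z_2,z_3,\dots,z_n)
=\sum_x N_{x_1x_2}^x\,s_{x,x_3,\dots,x_n}(z_0,z_2,z_3,\dots,z_n).
$$
\end{lem}
\begin{proof}
Choose $U'\to U_n$ as above.
Let $T$ be a resolution of the normalization of $(\bbP^1)^{n+1}$ in $U'$ which is an isomorphism over the smooth locus.
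Consider a point of $z_1=z_2$, or of $z_1=\infty$, lying on no other boundary divisor.
Near it, $T\to(\bbP^1)^{n+1}$ is a power map in the coordinate $z_1-z_2$, or $1/z_1$, and is the identity in $z_0,z_2,\dots,z_n$.
So $\partial/\partial z_0$ lifts to a holomorphic vector field.
As $\sigma_m$ is holomorphic on $T$, the function $s$ is locally bounded.
This proves the first claim.

Fix distinct $z_2,\dots,z_n$, and let $R$ be the $z_0$-line with small discs around $z_2,\dots,z_n,\infty$ removed.
For $\epsilon$ smaller than these discs, let $R_\epsilon\subset T$ be the preimage of $R\times\{z_1=z_2+\epsilon\}$.
By functoriality, the left side of the formula is computed by the restriction of the extended local system to the algebraic curve containing $R_0$.

The preimage of $R\times\{|z_1-z_2|\leq\epsilon\}$ retracts onto $R_0$, and this makes $R_\epsilon$ a finite cover of $R_0$ over $R$.
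So after pulling back to $R_\epsilon$, the restriction to $R_0$ agrees with the original local system on $R\times\{z_1=z_2+\epsilon\}$.
Loops in $R$ never pass between $z_1$ and $z_2$.
By the hexagon axiom and naturality, the latter local system is the one with a single point colored by $x_1\otimes x_2$, namely
$$
\bigoplus_x\bbV(x_0,x,x_3,\dots,x_n)^{\oplus N_{x_1x_2}^x}.
$$
Since $R$ is a deformation retract of $\bbC\setminus\{z_2,\dots,z_n\}$, the two local systems agree on a finite cover of this punctured line.
Now apply Theorem \ref{thm:Harmonic}(2).
\end{proof}

\begin{prop}\label{prop:Vanish}
We have $\sigma_m(\bbV(x_0,\dots,x_n))=0$ for all $m\geq1$ and all colors.
\end{prop}
\begin{proof}
The positive numbers $w_x=\FP(x)/\FP(\cB)$ satisfy $\sum_{x,y}w_xw_yN_{xy}^z=w_z$.
Define
$$
S_n(u_1,\dots,u_n)=\sum_{x_1,\dots,x_n}w_{x_1}\cdots w_{x_n}\,s_{x_1,\dots,x_n}(0,u_1^{-1},\dots,u_n^{-1}).
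$$
By Lemma \ref{lem:Collide}, $S_n$ has no poles on $\bbC^n$.
It is therefore a symmetric polynomial, homogeneous of degree $m$, and
\begin{equation}\label{eq:Merge}
S_n(u_2,u_2,u_3,\dots,u_n)=S_{n-1}(u_2,u_3,\dots,u_n).
\end{equation}
Fix $n\geq2$ and $u_1,\dots,u_n$.
For $0\leq a\leq m+2$, let $P(a)$ be the value of $S_{n+m}$ on the tuple consisting of $a$ copies of $u_1$, then $m+2-a$ copies of $u_2$, then $u_3,\dots,u_n$.
Writing $S_{n+m}$ in terms of power sums shows that $P$ is a polynomial in $a$ of degree at most $m$.
By \eqref{eq:Merge}, $P(a)=S_n(u_1,\dots,u_n)$ for the $m+1$ values $a=1,\dots,m+1$.
Hence $P$ is constant, and
$$
S_n(u_1,\dots,u_n)=P(0)=S_{n-1}(u_2,\dots,u_n).
$$
So $S_n$ is independent of $u_1$, and by symmetry it is constant.
Since its degree $m$ is positive, $S_n=0$, and then $S_1=0$ as well.

By translation invariance and Theorem \ref{thm:Harmonic}(1), at each point of $U_n$ we now have finitely many numbers $\alpha_i(\partial/\partial z_0)$, with positive weights independent of $m$, whose weighted $m$-th power sums vanish for all $m\geq1$.
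By the Vandermonde determinant these numbers are zero.
The same argument applies to each $\partial/\partial z_j$, so all the $\alpha_i$ vanish.
\end{proof}

\begin{cor}\label{cor:Links}
The value of a framed link in $S^3$ colored by simple objects of $\cB$ has absolute value at most $1$.
\end{cor}
\begin{proof}
Write the link as the closure of a colored braid $\beta$.
Up to a root of unity, its value is
$$
\sum_y d_y\Tr\big(\beta\text{ on }\Hom(1,y^*\otimes x_1\otimes\cdots\otimes x_n)\big).
$$
A power of $\beta$ is pure, so its eigenvalues have absolute value $1$ by Proposition \ref{prop:Vanish} and Theorem \ref{thm:Harmonic}(3).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Integral sets of coupons}\label{sec:Coupons}

From now on, $K$ is an algebraically closed extension of $\Qbar$ with a real valued non-archimedean absolute value extending $|\cdot|$, and $\cO$ is its valuation ring.
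We regard $\cB$ and $\cC$ as categories over $K$, and we enlarge $K$ when needed.

A \underline{word} is a formal tensor product of simple objects of $\cB$ and their duals.
A \underline{coupon} is a morphism between words.
Let $\Omega=\sum_xd_x\,x$ be the Kirby color.
Let $Y$ be a word, let $\{e_i\}$ be a basis of $\Hom(1,Y)$, and let $\{e^i\}\subset\Hom(Y,1)$ be the dual basis, so that $e^ie_j=\delta_{ij}$.
Since $\cB$ is modular, we have the killing relation
\begin{equation}\label{eq:Kill}
\big(\id_Y\text{ encircled by a $0$-framed unknot colored by }\Omega\big)=D^2\sum_ie_ie^i.
\end{equation}

\begin{defn}
Let $\cS$ be a set of coupons, and let $\kappa\in\{1,D\}$.
An \underline{$(\cS,\kappa)$-diagram} is a ribbon graph whose coupons lie in $\cS$ and whose strands are colored by simple objects, except that closed components may also be colored by $\Omega/\kappa$.
We call $\cS$ \underline{$\kappa$-integral} if every closed $(\cS,\kappa)$-diagram has its value in $\cO$.
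We say $\cS$ \underline{spans} if every coupon is a $K$-linear combination of $(\cS,\kappa)$-diagrams.
\end{defn}

Corollary \ref{cor:Links} says that the empty set is $1$-integral.
We will enlarge it to a $D$-integral set which contains the factors $e_i$ and $De^i$ of \eqref{eq:Kill} for every word.

\subsection{Adding bases}

We first need a bound on the denominators which arise from averaging over $\GL_N$.
Each permutation $\pi$ of $k$ letters gives an invariant tensor $t_\pi\in(\bbZ^N)^{\otimes k}\otimes(\bbZ^{N*})^{\otimes k}$, which is a product of $k$ copies of $\sum_ie_i\otimes e^i$.

\begin{lem}\label{lem:Reynolds}
Let $\xi$ be a tensor product of $k$ standard basis vectors of $\bbQ^N$ and $l$ dual basis vectors, and let $\xi^\natural$ be its equivariant projection to the $\GL_N$-invariants.
If $k\neq l$, then $\xi^\natural=0$.
If $k=l$, then $\xi^\natural=\sum_\pi c_\pi t_\pi$ with $|c_\pi|\leq(k+2)^C$, where $C$ depends only on $N$ and $p$.
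\end{lem}
\begin{proof}
The first claim follows from the action of scalar matrices.
Suppose $k=l$.
Each coordinate of $g\xi$ has the form $P(g)/\det(g)^k$, where $P\in\bbZ[g_{ij}]$ is homogeneous of degree $kN$.
Let $\square=\det(\partial/\partial g_{ij})$.
By Cayley's process \cite[\S4.5.3]{DK02}, the corresponding coordinate of $\xi^\natural$ is
$$
\frac{\square^kP}{\square^k\det^k},
\qquad\text{where}\qquad
\square^k{\det}^k=\prod_{i=0}^{N-1}\frac{(k+i)!}{i!}.
$$
A monomial $\prod g_{ij}^{a_{ij}}$ contributes an integer multiple of $\prod a_{ij}!$ to the numerator.
The $p$-adic valuation of $a!$ is $a/(p-1)+O(\log(a+2))$.
Hence $\prod a_{ij}!$ and the denominator both have valuation $kN/(p-1)+O(\log(k+2))$, and the coordinates of $\xi^\natural$ are bounded by $(k+2)^C$.

Finally, by the first fundamental theorem over $\bbZ$ \cite{DP76}, every invariant tensor with integer coordinates is an integer combination of the $t_\pi$.
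\end{proof}

The \underline{trivalent words} are the words $x\otimes y\otimes z^*$ with $x,y\neq1$, where we omit $z^*$ if $z=1$.
For such a word, $\Hom(1,Y)=\Hom(z,x\otimes y)$.
Bases of these spaces determine the matrices of the associator, the braiding, and their inverses, which we call the \underline{structure constants}.
Changes of basis form the gauge group.

We use Ocneanu rigidity in the following form \cite[\S2.7]{ENO05}, \cite{HT15}:
\begin{equation}\label{eq:Closed}
\text{the gauge orbit of the structure constants is Zariski closed.}
\end{equation}
Indeed, a point in the closure satisfies the pentagon and hexagon equations.
It is rigid, because the non-zero gauge invariant quantities $d_x^{-2}$, which are products of an entry of an associator and an entry of its inverse, do not change.
So it defines a braided fusion category, whose orbit is open in the variety of solutions and must therefore meet the original orbit.
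The same statement holds without the braiding.

\begin{prop}\label{prop:AddBases}
Let $\cS$ be $\kappa$-integral, and let $Y_1,\dots,Y_r$ be words.
Suppose that either
\begin{enumerate}[(a)]
\item $\cS$ spans, or
\item $\cS$ is empty and $Y_1,\dots,Y_r$ are the trivalent words.
\end{enumerate}
After enlarging $K$, each $\Hom(1,Y_j)$ has a basis $\{e_{j,i}\}$ such that
$\cS\cup\{e_{j,i}\}\cup\{(D^2/\kappa)e^{j,i}\}$
is $\kappa$-integral.
\end{prop}
\begin{proof}
Fix reference bases, and let $\bbG=\prod_j\GL(\Hom(1,Y_j))$.
Consider closed $(\cS,\kappa)$-diagrams $\Gamma$ with some extra empty slots, each of which accepts a vector in some $\Hom(1,Y_j)$ or a covector in some $\Hom(Y_j,1)$.
Let $\ell_\Gamma$ be the resulting multilinear form, multiplied by $D^2/\kappa$ for each covector slot.
Let $A\subset K[\bbG]$ be the $\cO$-span of the functions
$$
g\longmapsto\ell_\Gamma(g\xi),
$$
where $\xi$ is a tensor product of reference basis vectors and dual basis vectors.
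Disjoint union of diagrams makes $A$ a unital $\cO$-algebra.
We must find $g$ at which every element of $A$ has absolute value at most $1$.

\underline{Step 1: every constant $c\in A$ lies in $\cO$.}
Suppose we match the vector slots of $\Gamma$ with its covector slots, and insert $\sum_ie_i\otimes e^i$ in each pair.
By an isotopy, which drags the attached strands along, we can put each vector slot directly above its partner.
By \eqref{eq:Kill}, each pair together with its factor $D^2/\kappa$ becomes a circle colored by $\Omega/\kappa$.
The result is a closed $(\cS,\kappa)$-diagram, so its value lies in $\cO$.

Now $c^h$ is an $\cO$-linear combination of functions $\ell_\Gamma(g\xi)$ with $O(h)$ slots.
Averaging over $\bbG$ writes $c^h$ as the same combination of the numbers $\ell_\Gamma(\xi^\natural)$.
By Lemma \ref{lem:Reynolds} and the previous paragraph, $|c|^h$ is bounded by a polynomial in $h$.
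Hence $|c|\leq1$.

\underline{Step 2: an integral character.}
Let $R$ be the $K$-span of $A$, with the submultiplicative seminorm $\|f\|=\inf\{|\lambda|:f\in\lambda A\}$.
By Step 1, $\|1\|=1$.
A non-zero commutative Banach ring has a bounded multiplicative seminorm \cite[Theorem 1.2.1]{Ber90}.
Applying this to the completion of $R$ gives a valued extension $K'$ of $K$ and a $K$-algebra map $\chi:R\to K'$ with $|\chi(f)|\leq1$ for all $f\in A$.
We may take $K'$ algebraically closed.

\underline{Step 3: $\chi$ is evaluation at a point of $\bbG(K')$.}
In case (a), diagrams with one slot show that $R$ contains the entries of $g$ and $g^{-1}$.
So $R=K[\bbG]$, and we are finished.

In case (b), $\bbG$ is the gauge group.
The structure constants in the bases $ge_i$ are constant multiples of values of closed diagrams, so they lie in $R$.
An element of their stabilizer is a braided monoidal structure on the identity functor of $\cB$.
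This functor preserves twists, so it preserves every $\ell_\Gamma$.
Hence $R$ consists of regular functions on the orbit.
By \eqref{eq:Closed}, the structure constants generate the ring of all such functions.
So $\chi$ is a $K'$-point of the orbit, and it lifts to $\bbG(K')$.
\end{proof}

\begin{cor}\label{cor:Span}
For a suitable $K$, there is a $1$-integral set of coupons which spans.
\end{cor}
\begin{proof}
Apply case (b) with $\kappa=1$.
Trivalent vertices generate all morphisms.
\end{proof}

\subsection{Adding surgery}

\begin{lem}\label{lem:Burnside}
Let $H$ be a finite dimensional $K$-vector space, and let $\cA\subset\End(H)$ be closed under multiplication and span $\End(H)$.
If $\Tr$ is bounded on $\cA$, then $\cA$ is bounded.
\end{lem}
\begin{proof}
Choose a basis $a_i\in\cA$.
The coordinates $a\mapsto\Tr(aa_i)$ are bounded on $\cA$.
\end{proof}

We use the Reshetikhin--Turaev TQFT of $\cB$ \cite{Tur94,BK01}, which has no anomaly because both Gauss sums equal $D$.
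Suppose $M$ is obtained by surgery on a link $L\subset S^3$ with $l$ components, and $\Gamma$ is a ribbon graph in the complement of $L$.
Then $\tau(M,\Gamma)$ is $D^{-l-1}$ times the value of $L\cup\Gamma$ with $L$ colored by $\Omega$.
Thus $\cS$ is $D$-integral exactly when $D\,\tau(M,\Gamma)\in\cO$ for every closed connected oriented $M$ and every $\Gamma\subset M$ with coupons in $\cS$.

\begin{prop}\label{prop:Surgery}
A $1$-integral set $\cS$ which spans is $D$-integral.
\end{prop}
\begin{proof}
Choose an open book decomposition of $M$ with connected binding \cite{Mye78}, with page $\Sigma$ and monodromy $\phi$.
Cap off $\Sigma$ by a disc containing a marked point colored $x$, and let $V_x$ be the TQFT space of the resulting surface $\widehat\Sigma$.
A graph $\Gamma\subset\Sigma\times[0,1]$ gives an operator $\Gamma_x$ on $V_x$.
Let $\cA_x$ be the $\cO$-span of these operators, for graphs with coupons in $\cS$.
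It is an algebra under stacking.

Graphs in the handlebody $\Sigma\times[0,1]$ span the space $\bigoplus_xV_x\otimes V_x^*$ of its boundary, so $\cA_x$ spans $\End(V_x)$.
The number $\Tr(\Gamma_x)$ is the invariant of a graph in $\widehat\Sigma\times S^1$.
If we fix a surgery presentation of this manifold with $l$ components, then $1$-integrality gives $|\Tr(\Gamma_x)|\leq|D|^{-l-1}$ for all $\Gamma$.
By Lemma \ref{lem:Burnside}, $\cA_x$ is bounded.

The operator $\phi_x$ induced by $\phi$ normalizes $\cA_x$, since $\phi$ carries graphs to graphs.
So conjugation by $\phi_x$ has bounded powers, and all eigenvalues of $\phi_x$ have the same absolute value.
That value is $1$, because $\phi$ is a product of Dehn twists and hence $\det\phi_x$ is a root of unity.
For $a\in\cA_x$ we have $(\phi_xa)^h\in\phi_x^h\cA_x$ for all $h\geq1$.
Thus $\phi_xa$ has spectral radius at most $1$, and $\Tr(\phi_xa)\in\cO$.

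Finally, the complement of a thickened page in $M$ is a handlebody.
Any graph $\Gamma\subset M$ can be moved off the spine of this handlebody, and so into the thickened page.
Gluing in the binding gives
\begin{equation*}
D\,\tau(M,\Gamma)=\sum_xd_x\Tr(\phi_x\Gamma_x)\in\cO.\qedhere
\end{equation*}
\end{proof}

\begin{cor}\label{cor:AllWords}
For a suitable $K$, there is a $D$-integral set $\cS$ which contains, for every word $Y$, a basis $\{e_i\}$ of $\Hom(1,Y)$ and the multiples $De^i$ of its dual basis.
\end{cor}
\begin{proof}
Start with Corollary \ref{cor:Span} and Proposition \ref{prop:Surgery}.
Apply case (a) of Proposition \ref{prop:AddBases} with $\kappa=D$ to each of the countably many words in turn, and take the union of the sets and of the fields.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A $p$-adic norm on $\cC$}\label{sec:Norm}

We enlarge $K$ once more, so that it is spherically complete and $|K^\times|=\bbR_{>0}$.
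All norms below are ultrametric.
Over such a field, a norm on a finite dimensional space has an orthonormal basis, and two norms have a common orthogonal basis \cite[\S1]{BE21}.
In particular, the suprema defining dual norms are attained, and each norm equals its double dual.

Let $\cW_\cB$ be the category whose objects are formal finite direct sums of words, with the morphisms of $\cB$.
Let $\cW_\cC$ have the same objects, with morphism spaces $\Hom_\cC(FY,FZ)$.

\begin{defn}
A \underline{tensor norm} on $\cW_\cB$ or $\cW_\cC$ is a norm on each morphism space such that
$$
\|gf\|\leq\|g\|\,\|f\|
\quad\text{and}\quad
\|f\otimes g\|\leq\|f\|\,\|g\|,
$$
and such that identities, cups, caps, and the inclusions and projections of formal direct sums have norm at most $1$.
Its \underline{dual norm} and \underline{exponent} are
$$
\|f\|_*=\sup_{\|g\|\leq1}|\tr(gf)|
\quad\text{and}\quad
\eta=\inf_{f\neq0}\frac{\|f\|_*}{\|f\|},
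$$
where the infimum is over all morphism spaces.
\end{defn}

\begin{facts}\label{facts:Norm}
\mbox{}
\begin{enumerate}[(1)]
\item
On $\End(1)=K$ the norm is $|\cdot|$, and $\|f\|_*\leq\|f\|$ for all $f$.
\item
Bending strands is an isometry for both norms.
\item
The dual norms of $fg$, $gf$, $f\otimes g$ and $g\otimes f$ are at most $\|f\|_*\|g\|$.
\item
Every eigenvalue of an endomorphism $f$ has absolute value at most $\|f\|$.
\end{enumerate}
\end{facts}

These follow directly from the definition, using partial traces for (3).
Note also that seminorms which satisfy the axioms and equal $|\cdot|$ on $\End(1)$ are automatically norms, since the trace pairing is non-degenerate.

\begin{prop}\label{prop:CenterNorm}
$\cW_\cB$ has a tensor norm of exponent at least $|D|$ for which the braidings and their inverses have norm at most $1$.
\end{prop}
\begin{proof}
Take $\cS$ as in Corollary \ref{cor:AllWords}.
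For a coupon $f$, let $\|f\|$ be the infimum of those $|\lambda|$ for which $f/\lambda$ is an $\cO$-linear combination of $(\cS,D)$-diagrams.
For direct sums, take the maximum over matrix entries.
Since $\cS$ is $D$-integral, this is a tensor norm.
For a word $Y$ and $f\in\Hom(1,Y)$, we have $f=\sum_i(e^if)e_i$ and $|De^if|\leq\|f\|_*$.
Hence $|D|\,\|f\|\leq\|f\|_*$, and the general case follows by bending.
\end{proof}

\subsection{The spectral norm}

Let $I\in\cW_\cB$ be the image of $1$ under the right adjoint of $F$.
For $f:FY\to1$, let $\tilde f:Y\to I$ be the adjoint morphism, and put $\|f\|_0=\|\tilde f\|$.
The adjoint of $f\otimes g$ is $\mu\circ(\tilde f\otimes\tilde g)$ for a fixed morphism $\mu:I\otimes I\to I$.
So for $b$ in $\cW_\cB$,
\begin{equation}\label{eq:Zero}
\|f\otimes g\|_0\leq\|\mu\|\,\|f\|_0\|g\|_0
\quad\text{and}\quad
\|f\circ Fb\|_0\leq\|f\|_0\|b\|.
\end{equation}

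\begin{defn}
For $f:FY\to1$, let
$$
\|f\|=\lim_{h\to\infty}\|f^{\otimes h}\|_0^{1/h}.
$$
By \eqref{eq:Zero} the limit exists and is at most $\|\mu\|\,\|f\|_0$.
For $f:FY\to FZ$, let $\|f\|=\|\hat f\|$, where $\hat f:F(Y\otimes Z^*)\to1$ is obtained by bending.
\end{defn}

\begin{lem}\label{lem:Spectral}
This is a tensor norm on $\cW_\cC$ with the following properties.
\begin{enumerate}[(1)]
\item
$\|Fb\|\leq\|b\|$ and $\|Fb\|_*\geq|D|\,\|Fb\|$ for every morphism $b$ of $\cW_\cB$.
\item
Its exponent $\eta$ is positive.
\item
$\|f\otimes g\|=\|f\|\,\|g\|$ for $f:FY\to1$ and $g:FZ\to1$.
\end{enumerate}
\end{lem}
\begin{proof}
Half-braidings are natural for all morphisms of $\cC$.
So we can reorder a tensor product of morphisms with target $1$ by composing with a braid, and this does not change $\|\cdot\|_0$.
Applying this to $(f\otimes g)^{\otimes h}$ and to the terms of $(f+f')^{\otimes h}$, we obtain from \eqref{eq:Zero} that
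$$
\|f\otimes g\|\leq\|f\|\,\|g\|,
\qquad
\|f+f'\|\leq\max(\|f\|,\|f'\|),
\qquad
\|f\circ Fb\|\leq\|f\|\,\|b\|
$$
for morphisms $f,f',g$ with target $1$.
On scalars, $\|\cdot\|=|\cdot|$.
For general $f$ and $g$, the bent forms of $gf$ and $f\otimes g$ are obtained by composing $\hat f\otimes\hat g$ with a cup and with a braid, respectively.
This proves the axioms, and also $\|Fb\|\leq\|b\|$.
Since $F$ preserves traces,
$$
\|Fb\|_*\geq\|b\|_*\geq|D|\,\|b\|\geq|D|\,\|Fb\|,
$$
which proves (1).

By semisimplicity there is a morphism $u:1\to FI$ with $\tr(\tilde g)=gu$ for all $g:FI\to1$.
Given $f:FY\to1$, Proposition \ref{prop:CenterNorm} provides $b:I\to Y$ with $\|b\|\leq1$ and $|\tr(\tilde fb)|\geq|D|\,\|f\|_0$.
Since $\tr(\tilde fb)=f\circ Fb\circ u$, we get
$$
\|f\|_*\|u\|\geq|D|\,\|f\|_0\geq|D|\,\|f\|/\|\mu\|,
$$
which proves (2).

Composing $f\otimes g$ with $a\otimes\id$ for $a:1\to FY$ shows that $\|f\otimes g\|\geq\|f\|_*\|g\|\geq\eta\|f\|\,\|g\|$.
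Apply this to $f^{\otimes h}$ and $g^{\otimes h}$, take $h$-th roots, and let $h\to\infty$ to obtain (3).
\end{proof}

\subsection{The exponent of the spectral norm}

The lower bound for $\eta$ just found involves the unknown constants $\|\mu\|$ and $\|u\|$.
To remove them, we show that the worst ratio $\|f\|_*/\|f\|$ is also the typical one in high tensor powers.
The first step is to detect $\eta$ by an eigenvalue.

\begin{lem}\label{lem:Eigenvalue}
For $0<r<1/\eta$, there are an object $Y$ and an element $c\in\End_\cC(FY)$ with $\|c\|_*\leq1$ which has an eigenvalue of absolute value greater than $r$.
\end{lem}
\begin{proof}
Choose $r<r'<1/\eta$ and a non-zero $f:FY\to1$ with $\|f\|_*\leq\|f\|/r'$.
Let $H=\Hom(1,FY)$, and let $J$ be the unit ball of $\End_\cC(FY)$ for the dual norm.
For $a\in H$, Lemma \ref{lem:Spectral}(3) gives $\|af\|=\|a\|\,\|f\|$.
By double duality there is a $c\in J$ with
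$$
\|a\|\,\|f\|=|\tr(caf)|=|fca|\leq\|f\|_*\|ca\|,
$$
so that $\|ca\|\geq r'\|a\|$.

Choose $\varpi\in K$ with $|\varpi|=r$.
Iterating the last inequality shows that the semigroup generated by $\varpi^{-1}J$ has unbounded image in $\End(H)$.
This image spans $\End(H)$ by semisimplicity.
By Lemma \ref{lem:Burnside}, one of its elements has an eigenvalue of absolute value greater than $1$.
That is, some product $c_h\cdots c_1$ of elements of $J$ has an eigenvalue of absolute value greater than $r^h$.

Now replace $Y$ by $Y^{\oplus h}$, and let $c$ be the cyclic block matrix with entries $c_1,\dots,c_h$.
Then $\|c\|_*\leq1$, and $c^h$ is block diagonal with one block equal to $c_h\cdots c_1$.
\end{proof}

\begin{thm}\label{thm:Norm}
The spectral norm on $\cW_\cC$ has exponent $\eta\geq|D|$.
\end{thm}
\begin{proof}
Suppose $\eta<|D|$.
As $|D|\leq1$, we may choose $1<r<1/\eta$.
Take $Y$ and $c$ as in Lemma \ref{lem:Eigenvalue}.
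Let $FY=\bigoplus_\lambda Q_\lambda$ be the decomposition in $\cC$ into generalized eigenobjects of $c$, and let $Q$ be the sum of the $Q_\lambda$ with $|\lambda|\leq r$.
Then $\FP(Q)<\FP(Y)$.

For $h\geq1$, let $W=\End_\cC(FY^{\otimes h})$, and put
$$
w=\dim W,
\qquad
w'=\dim\End_\cB(Y^{\otimes h}),
\qquad
w''=\dim\Hom_\cC(FY^{\otimes h},Q^{\otimes h}).
$$
In any fusion category $\cE$ we have $\dim\Hom(U,V)\leq\FP(U)\FP(V)$, and Cauchy--Schwarz gives $\dim\End(U)\geq\FP(U)^2/\FP(\cE)$.
Hence
\begin{equation}\label{eq:Growth}
\frac{w'}{w}\geq\frac1{\FP(\cB)}
\quad\text{and}\quad
\frac{w''}{w}\leq\FP(\cC)\left(\frac{\FP(Q)}{\FP(Y)}\right)^h.
\end{equation}

Let $c^{(i)}\in W$ act by $c$ on the $i$-th tensor factor, and consider
$$
\gamma=t_0\id+t_1c^{(1)}+\cdots+t_hc^{(h)},\qquad t_i\in\cO.
$$
By Facts \ref{facts:Norm}, $\|\gamma\|_*\leq1$.
On $Q_{\lambda_1}\otimes\cdots\otimes Q_{\lambda_h}$ its only eigenvalue is $t_0+\sum_it_i\lambda_i$.
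The residue field of $K$ is infinite, so we can choose the $t_i$ such that each of these finitely many eigenvalues has absolute value $\max(1,|\lambda_1|,\dots,|\lambda_h|)$.
The operator $L_\gamma$ of left multiplication by $\gamma$ on $W$ then satisfies
\begin{equation}\label{eq:DetLower}
|\det L_\gamma|\geq r^{w-w''}.
\end{equation}

Choose a basis $f_1,\dots,f_w$ of $W$ which is orthogonal for both norms, with $\|f_i\|=1$ and $\|f_i\|_*=\eta_i\geq\eta$.
Since $\|\gamma f_j\|_*\leq1$, the entries in row $i$ of $L_\gamma$ have absolute value at most $1/\eta_i$.
Thus
\begin{equation}\label{eq:DetUpper}
|\det L_\gamma|\prod_i\eta_i\leq1.
\end{equation}
Every non-zero $f$ in the span of those $f_i$ with $\eta_i<|D|$ satisfies $\|f\|_*<|D|\,\|f\|$.
By Lemma \ref{lem:Spectral}(1), this span meets $F(\End_\cB(Y^{\otimes h}))$ only in $0$.
So at least $w'$ of the $\eta_i$ are at least $|D|$.
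Together with \eqref{eq:DetLower} and \eqref{eq:DetUpper}, this gives
$$
r^{w-w''}\,\eta^w\,(|D|/\eta)^{w'}\leq1.
$$
Take $w$-th roots and let $h\to\infty$.
By \eqref{eq:Growth}, we get $r\eta\,(|D|/\eta)^{1/\FP(\cB)}\leq1$.
Letting $r\to1/\eta$ gives $|D|\leq\eta$, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Divisibility and integral forms}

\begin{cor}\label{cor:Spherical}
In a spherical fusion category $\cC$, the dimension of each simple object $X$ divides $\dim\cC$.
\end{cor}
\begin{proof}
Choose $Y$ such that $X$ is a summand of $FY$, and let $e\in\End_\cC(FY)$ be the projection onto the $X$-isotypic component.
For every $g\in\End_\cC(FY)$,
$$
\tr(ge)=\dim(X)\Tr\big(g\text{ on }\Hom(X,FY)\big).
$$
By Facts \ref{facts:Norm}(4), $\|e\|_*\leq|\dim X|$ and $\|e\|\geq1$.
Theorem \ref{thm:Norm} now gives $|D|\leq|\dim X|$.
This holds for every non-archimedean absolute value on $\Qbar$.
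\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
A fusion category $\cE$ has a spherical double cover of dimension $2\dim\cE$, in which each simple $X$ has a lift whose squared dimension is $|X|^2$ \cite[Remark 3.1 and Proposition 5.14]{ENO05}.
So $|X|^2$ divides $4(\dim\cE)^2$ by Corollary \ref{cor:Spherical}.

Now let $X$ be a simple object of the component $\cM_{ij}$ of $\cM$.
All components have global dimension $D$ \cite[Proposition 2.17]{ENO05}.
Let $s$ exchange the two factors of $\cM\boxtimes\cM$.
The corner of $(\cM\boxtimes\cM)\rtimes\bbZ/2\bbZ$ at $1_i\boxtimes1_j$ is a fusion category
$$
\cE=(\cM_{ii}\boxtimes\cM_{jj})\oplus(\cM_{ij}\boxtimes\cM_{ji})s
$$
of dimension $2D^2$.
It contains the simple object $(X\boxtimes X^*)s$, of squared norm $|X|^4$.
Thus $|X|^4$ divides $16D^4$, and $4D^2/|X|^2\in\Zbar$.
Applying this to $X^{\boxtimes h}\in\cM^{\boxtimes h}$ gives $4(D^2/|X|^2)^h\in\Zbar$ for all $h$.
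Hence $D^2/|X|^2\in\Zbar$.

An indecomposable module category over a fusion category $\cC$ is a component $\cM_{12}$ of a multifusion category with $\cM_{11}=\cC$.
If $\cC$ is pseudo-unitary, then so is $\cE$, and therefore $|X|^2=\FP(X\otimes X^*)$.
So $\FP(X\otimes X^*)^{1/2}$ divides $\FP(\cC)$, which is the strong Frobenius property.

The modules over a semisimple Hopf algebra $H$ form a pseudo-unitary fusion category of dimension $\dim H$, and a rational algebraic integer is an integer.
This proves part (1) of Conjecture \ref{conj:Main}.
For part (2), take $\cM$ to be the category of projections of the planar algebra.
\end{proof}

\subsection{Integral $6j$-symbols}

\begin{lem}\label{lem:Local}
If $|D|=1$, then over the field $K$ of Section \ref{sec:Norm} there are bases in which the associators of $\cC$ and their inverses have entries in $\cO$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:Norm}, the norm equals the dual norm.
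The unit ball $\Lambda$ of $\End_\cC(FY)$ is a finitely generated $\cO$-module and a ring, so it preserves a lattice in each $\Hom(X,FY)$.
Hence it lies in a product $\Lambda'\subset\End_\cC(FY)$ of matrix rings over $\cO$.
Elements of $\Lambda'$ have trace in $\cO$, so they have dual norm at most $1$.
Thus $\Lambda=\Lambda'$.

We can therefore represent each simple $X$ by a minimal idempotent $e_X$ of norm $1$ on some $FY_X$, taking $e_1=\id_1$.
Apply the previous paragraph to $(Y_X\otimes Y_{X'})\oplus\bigoplus_ZY_Z$.
Since projective $\cO$-modules are free, we can write
$$
e_X\otimes e_{X'}=\sum_av_av^a,\qquad v^av_b=\delta_{ab}\,e_{Z_a},
$$
where all $v_a$ and $v^a$ have norm at most $1$.
Use the $v_a$ as trivalent vertices, with the identity when $X$ or $X'$ is the unit.
An entry $\lambda$ of an associator or its inverse is defined by an equation which expresses $\lambda e_Z$ as a composite of four such vertices, tensored with identities.
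Hence $|\lambda|\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Integral}]
Let $\cC$ be defined over the number field $E$, and let $R=\cO_E[1/D]$.
The gauge orbit of the associators and their inverses is geometrically irreducible, and it is closed by \eqref{eq:Closed}.
Let $\mathcal X$ be its closure in affine space over $R$.
By Lemma \ref{lem:Local}, applied to each prime of $R$, the map $\mathcal X\to\Spec R$ is surjective.

Rumely's theorem \cite{Rum86,MB89} states that an irreducible affine scheme of finite type which surjects onto $\Spec R$, with geometrically irreducible generic fiber, has a point over the integral closure of $R$ in $\Qbar$.
Such a point of $\mathcal X$ lies on the orbit and has coordinates in $\Zbar[1/D]$.
\end{proof}

\subsection{Spoke subfactors}

\begin{proof}[Proof of Corollary \ref{cor:3G}]
The even half has dimension $n(1+d^2)=nd\sqrt{n^2+4}$, and $d$ is a unit.
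Choose bases as in Theorem \ref{thm:Integral}, and let $\rho$ be the object represented by a strand of the reduced planar algebra.
Let $v:1\to\rho\otimes\rho$ and $v_g:g\rho\to\rho\otimes\rho$ be the basis vertices, with duals $v'$ and $v_g'$.
Then $p_g=v_gv_g'$, and the cup and cap are $\lambda v$ and $d\lambda^{-1}v'$ for some scalar $\lambda$.
A closed diagram of upright 2-boxes has as many cups as caps, so $\lambda$ cancels.
Its value is therefore an integer polynomial in $d$ and the entries of the associators and their inverses.
\end{proof}

In particular, this applies to the inner products $\langle\beta_{h,k,\ell},\xi_{h',k',\ell'}\rangle$ between the two kinds of triangles in the Yang--Baxter relation of \cite{LP15}.
We end by illustrating Theorem \ref{thm:Main} as a test for principal graphs.

\begin{ex}
Lengthen each of the $n\geq2$ arms of the $3^G$ graph by one edge.
The even vertices then have dimensions $1$ and $t=[3]$, each $n$ times, and $[5]=t^2-t-1$.
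The eigenvalue equation at the branch point is
$$
t^2-(n+1)t+(n-1)=0.
$$
So the index is a quadratic irrational, and cyclotomicity gives no obstruction.
Modulo $t$ we have $n\equiv1$, and hence $D=n+nt^2+[5]^2\equiv2$.
By Theorem \ref{thm:Main}, a subfactor with this graph can exist only if $t$ divides $2$.
Taking norms, $n-1$ divides $4$, so $n\in\{2,3,5\}$.
\end{ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
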